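\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumitem, fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{fact}[equation]{Fact}
\newtheorem{construction}[equation]{Construction}
\newtheorem{ex}[equation]{Example}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\av}{av}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Lin}{\mathsf{Lin}}
\newcommand{\Uni}{\mathsf{Uni}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
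\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}\newcommand{\fB}{\mathfrak{B}}
\newcommand{\sA}{\mathsf{A}}\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}\newcommand{\sE}{\mathsf{E}}
\newcommand{\sM}{\mathsf{M}}\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}\newcommand{\sW}{\mathsf{W}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\bbC}{\mathbb{C}}\newcommand{\bbR}{\mathbb{R}}\newcommand{\bbE}{\mathbb{E}}

\begin{document}
\title{Unitarity for higher fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Iterated enrichment in unitary categories gives a notion of unitary $n$-category.
We prove, in every dimension, that an $n$-category with adjoints and finite hom categories has at most one unitary structure up to equivalence, and that all linear functors between such unitary $n$-categories are unitarizable.
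For $n\geq 3$, a unitary structure exists if and only if the anyon theory on each 3-dimensional defect is unitarizable.
Thus unitarity is a property of a fusion $n$-category, every braided fusion 2-category is unitary, and non-unitary anyon theories are the only obstruction to extending a unitary structure along higher idempotent completion.
\end{abstract}
\maketitle

\section{Introduction}

Unitarity for braided-enriched monoidal categories was defined in \cite{DHP}, as a step toward unitarity for higher categories and a unitary form of the higher idempotent completion of \cite{DR,GJF}.
Several definitions of unitary higher category are now available \cite{KZ22,FHJF,CFH,FMPS}; see \cite{FHPW} for 3-Hilbert spaces and \cite{Wes} for a proposal in every dimension.
Higher fusion categories, however, are constructed and classified algebraically \cite{DHJF}.
To use them as symmetries of quantum systems, one needs to know which of them are unitary, in how many ways, and whether their functors and condensations are unitary as well.

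For fusion 1-categories, much is known.
Every braiding on a unitary fusion category is unitary \cite{Gal}, a unitary structure is unique when it exists \cite{Reu}, and separable algebras are unitarizable \cite{CGGH,GYZ}.
To our knowledge, there was no comparable theorem for fusion $n$-categories with $n\geq 2$.
In this article, we prove uniqueness for all $n$, and we reduce existence to braided fusion 1-categories.

A \emph{unitary $n$-category} is a category enriched in unitary $(n-1)$-categories, starting from finite semisimple $\rm C^*$-categories.
We call an $n$-category \emph{locally finite} if it has adjoints and its hom categories have finitely many components at every level (see \S\ref{sec:background} below).
For an $(n-3)$-morphism $x$, the category
$$\fB(x):=\End(1_x)$$
is a direct sum of braided fusion categories.
Physically, $x$ is a 3-dimensional defect and $\fB(x)$ is its anyon theory.

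\begin{thmalpha}\label{thm:A}
Let $n\geq 3$, and let $\cC$ be a locally finite linear $n$-category.
\begin{enumerate}[label=(\arabic*)]
\item $\cC$ is unitarizable if and only if $\fB(x)$ is unitarizable for every $(n-3)$-morphism $x$.
\item In this case, the space of unitary structures on $\cC$ is an Eilenberg--MacLane space $K(\bbR^{\pi_0\cC},n)$. In particular, it is connected.
\item Every linear functor between locally finite unitary $n$-categories is unitarizable, uniquely up to unitary equivalence.
\end{enumerate}
\end{thmalpha}

Here, $\pi_0\cC$ is the set of components of $\cC$.
In the monoidal setting, the ambiguity by positive scalars in (2) disappears.

\begin{thmalpha}\label{thm:B}
For all $n\geq 1$ and $1\leq k\leq\infty$, forgetting the dagger is a fully faithful functor of $\infty$-categories
\[
\left\{\,\parbox{4.4cm}{\rm Unitary $k$-tuply monoidal fusion $n$-categories}\,\right\}
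\,\,\hookrightarrow\,\,
\left\{\,\parbox{3.5cm}{\rm $k$-tuply monoidal fusion $n$-categories}\,\right\}.
\]
For $n=2$, its image consists of those $\cC$ for which $\Omega\cC=\End(1_\cC)$ is unitarizable.
For $n\geq 3$, its image consists of those $\cC$ for which every $\fB(x)$ is unitarizable.
\end{thmalpha}

Here, a \emph{fusion $n$-category} is a finite monoidal $n$-category with duals and simple unit.
The morphisms are all $k$-tuply monoidal functors, not only the equivalences.
Restricting to equivalences when $n=1$ recovers the theorem of \cite{Reu}.

\begin{cor*}
Every braided fusion 2-category has a contractible space of unitary structures.
In particular, the Drinfeld center of any fusion 2-category, unitary or not, is unitary.
\end{cor*}

We do not require idempotent completeness below the top level, since the completion of even the trivial 3-category contains the Yang--Lee category as an object.
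The next theorem says that such defects are the only problem.
It concerns \emph{dense} functors (Definition \ref{defn:dense}), which include those obtained by adjoining condensates at any level.

\begin{thmalpha}\label{thm:C}
Let $n\geq 3$, and let $\cA\to\cC$ be a dense functor of locally finite $n$-categories with $\cA$ unitary.
The space of extensions of the unitary structure to $\cC$ is contractible if every $\fB(x)$ in $\cC$ is unitarizable, and is empty otherwise.
\end{thmalpha}

The proof is by induction on $n$, starting from \cite{CGGH,GYZ}.
Beyond $n=2$, all obstructions lie in a Hochschild complex of real vector spaces, as in the obstruction theory of \cite{Rob}.
We contract this complex in the spirit of the proof of Ocneanu rigidity in \cite{ENO}.
That proof averages over simple objects weighted by their dimensions, and we have neither at our disposal.
Instead, we build conditional expectations from iterated adjoints and average against the limit of a random walk (\S\ref{sec:averaging}).
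A separate argument shows that surfaces inherit unitarity from the 3-dimensional defects on their two sides (\S\ref{sec:characterization}).

Our daggers act on top morphisms only.
The higher Hilbert spaces of \cite{CFH,Wes} also carry duality and trace data, which we do not construct.
Nor do we decide which braided fusion 1-categories are unitarizable.

\section{Background}\label{sec:background}

We work over $\bbC$, write composites from left to right, and suppress associators.
A dot denotes composition of, or whiskering by, 1-morphisms.
The symbol $\circ$ denotes the same operations inside a hom category.

\subsection{Linear and unitary $n$-categories}

For a symmetric monoidal $\infty$-category $\sV$, let $\Cat(\sV)$ be the symmetric monoidal $\infty$-category of $\sV$-enriched categories \cite{GH}.
Each $\cA\in\Cat(\sV)$ has a space of objects $\iota\cA$, whose paths are the equivalences in $\cA$.
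A set $X$ of objects meeting every equivalence class presents $\cA$ as an algebra over the colored operad for categories with object set $X$.
The fiber of $\Map(\cA,\cB)\to\Map(X,\iota\cB)$ over $f$ is then the space of algebra maps $\cA\to f^*\cB$.

\begin{defn}
Let $\Lin_1$ consist of finite semisimple categories, linear functors, and natural isomorphisms.
Let $\Uni_1$ consist of finite semisimple $\rm C^*$-categories, dagger functors, and unitary natural isomorphisms.
Both are symmetric monoidal under the Deligne product.
The \emph{linear} and \emph{unitary $n$-categories} are the objects of
$$\Lin_n:=\Cat(\Lin_{n-1})\qquad\text{and}\qquad\Uni_n:=\Cat(\Uni_{n-1}).$$
There is a symmetric monoidal forgetful functor $U:\Uni_n\to\Lin_n$.
The space of \emph{unitary structures} on $\cC$ is the fiber over $\cC$ of the induced map on spaces of objects.
For unitary $\cA,\cB$, the space $\Phi_F$ of \emph{unitarizations} of $F:U\cA\to U\cB$ is the fiber of $\Map(\cA,\cB)\to\Map(U\cA,U\cB)$ over $F$.
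\end{defn}

Thus the $n$-morphisms of a unitary $n$-category carry a positive dagger, all compositions preserve it, and all top coherence isomorphisms are unitary.
For $n=2$, these are $\rm C^*$ 2-categories.

\begin{defn}
For an object $a$ of a linear $n$-category $\cA$, set $S(a):=\End(a)$ if $n=1$, and $S(a):=S(1_a)$, computed in $\cA(a,a)$, if $n\geq2$.
In the latter case $S(a)$ is commutative and semisimple.
We write $R(a)$ for the real span of its idempotents, with its usual order.
A 1-morphism $u:a\to a'$ gives homomorphisms with central images
$$S(a)\longrightarrow S(u)\longleftarrow S(a'),\qquad z\mapsto z\cdot u,\quad z'\mapsto u\cdot z'.$$
We say $z,z'$ \emph{agree along} $u$ if $z\cdot u=u\cdot z'$.
For a linear functor $F$ out of $\cA$, let $R(F)$ be the real algebra of \emph{natural families} $z_a\in R(Fa)$, i.e., those which agree along every $Fu$.
\end{defn}

\begin{defn}
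Let $n\geq2$.
A \emph{point} of $\cA$ is a pair $(a,e)$ with $e\in S(a)$ a minimal idempotent.
It is \emph{joined} to $(a',e')$ if $e\cdot u\cdot e'\neq0$ for some $u:a\to a'$.
The classes of the equivalence relation generated by this are the \emph{components} (cf.~\cite{DR}), so that $R(\id_\cA)=\bbR^{\pi_0\cA}$.
A set $\Gamma$ of objects \emph{dominates} $\cA$ if every point is joined to a point of an object in $\Gamma$.

Every linear 1-category is \emph{finite}.
For $n\geq2$, we call $\cA$ \emph{locally finite} if its hom categories are finite and its 1-morphisms have both adjoints.
It is \emph{finite} if in addition a finite set dominates it.
It is \emph{locally unitary} if it is locally finite and the multifusion category $\End(f)$ is unitarizable for every $(n-2)$-morphism $f$.
\end{defn}

These properties pass to tensor products.
A \emph{fusion $n$-category} is an algebra $\cC$ in $\Lin_n$ whose one-object delooping is locally finite, with $S(1_\cC)=\bbC$.
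The fusion 2-categories of \cite{DR} are examples.

\begin{lem}\label{lem:objects}
Let $\cB$ be a unitary $n$-category with $n\geq2$.
The fiber $\Phi_b$ of $\iota\cB\to\iota U\cB$ over any $b$ is a $K(R(b),n-1)$, and the boundary map $S(b)^\times=\pi_n(\iota U\cB,b)\to\pi_{n-1}\Phi_b$ is $z\mapsto\log|z|$.
\end{lem}
\begin{proof}
Every object of $U\cB$ comes from $\cB$, and so does every 1-morphism.
Two 1-morphisms which become equivalent in $U\cB$ are equivalent in $\cB$, by polar decomposition if $n=2$ and by induction if $n\geq3$.
Hence a 1-morphism which becomes invertible is invertible.
So $\Phi_b$ is connected, and its loop space is the fiber of $\iota\cB(b,b)\to\iota U\cB(b,b)$ over $1_b$.
For $n=2$, this fiber is $S(b)^\times$ modulo unitaries.
For $n\geq3$, we use induction.
\end{proof}

The identification $\pi_{n-1}\Phi_b=R(b)$ is therefore natural for unitary functors and additive under tensor products.

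\subsection{Unitarizable multifusion categories}

\begin{fact}[\cite{CGGH,GYZ}]\label{fact:modules}
Every separable algebra in a unitary multifusion category $\sA$ is isomorphic to a Q-system.
Consequently, every finite semisimple $\sA$-module category is unitarizable, and the 2-category $\Mod(\sA)$ underlies a unitary 2-category, the Q-system completion of \cite{CHJP}.
\end{fact}

Clearly, unitarizability passes to direct sums, summands, Deligne products, and full multifusion subcategories.
By Fact \ref{fact:modules}, it passes from $\sA$ to each dual category $\Fun_\sA(\sM,\sM)$.
So a multifusion category is unitarizable if and only if one fusion corner of each indecomposable summand is.
Unitarizability also passes along a dominant tensor functor $\sA\to\sB$, since $\sB^{\rm mp}=\Fun_\sB(\sB,\sB)$ is a full subcategory of $\Fun_\sA(\sB,\sB)$.

\section{Unitarizations of functors}

Let $F:U\cA\to U\cB$ be a linear functor between unitary $n$-categories, and let $X$ present $\cA$.
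Evaluation at objects gives a fiber sequence
\begin{equation}\label{eq:fibration}
\Phi^0_F\longrightarrow\Phi_F\longrightarrow\prod_{a\in X}\Phi_{Fa}=K(C^0,n-1),\qquad C^0:=\prod_{a\in X}R(Fa).
\end{equation}
Here, $\Phi_F^0$ is the space of unitarizations with a prescribed map on objects.

\begin{thm}\label{thm:main}
Let $n\geq2$.
\begin{enumerate}[label=(\arabic*)]
\item If $\cA,\cB$ are locally finite, then $\Phi_F^0$ is a $K(C^0/R(F),n-2)$ and $\Phi_F$ is a $K(R(F),n-1)$.
Moreover, \eqref{eq:fibration} identifies $\pi_{n-1}\Phi_F$ with $R(F)\subseteq C^0$.
\item Every locally unitary $n$-category is unitarizable.
\end{enumerate}
\end{thm}

By a $K(V,0)$, we mean a $V$-torsor.
We treat $n=2$ now, and the inductive step in \S\ref{sec:induction}.

\begin{proof}[Proof for $n=2$]
(1) The space $\Phi^0_F$ is a set.
Suppose first that $X$ is finite, so that $F$ is a tensor functor between the unitary multifusion categories $\sA=\bigoplus\cA(a,a')$ and $\sB=\bigoplus\cB(Fa,Fa')$.
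By Fact \ref{fact:modules}, the $\sA$--$\sB$ bimodule category $\sB$ is equivalent to a unitary one, $\sM$.
If $m\in\sM$ is the image of $1_\sB$, then $b\mapsto m\lhd b$ is a unitary equivalence of right $\sB$-modules $\sB\to\sM$.
The left $\sA$-action on $\sM$ thus defines a dagger tensor functor $\sA\to\sB$, which is monoidally isomorphic to $F$.
So $\Phi^0_F\neq\emptyset$.

Now let $X$ be arbitrary, and suppose $F$ is unitary.
By polar decomposition, $\Phi^0_F$ is the set of positive monoidal natural automorphisms $h_u\in\End(Fu)$.
Fix such an $h$, and form a graph whose vertices are the pairs $(a,e)$ with $e\in S(Fa)$ a minimal idempotent.
Draw an edge of weight $\lambda$ from $(a,e)$ to $(a',e')$ whenever $\lambda$ is an eigenvalue of some $\log h_u$ on the summand $e\cdot Fu\cdot e'$.
In a multifusion category, a composite of nonzero objects through a simple summand of the unit is nonzero.
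Thus a path of total weight $\lambda$ gives an edge of weight $\lambda$.
Only finitely many eigenvalues occur on $\cA(a,a)$, so every closed path has weight zero.
By taking adjoints, every edge has an edge in the opposite direction.
Hence the weights are the differences of a potential, i.e.,
$$\log h_u=Fu\cdot z_{a'}-z_a\cdot Fu\qquad\text{for some }z\in C^0.$$
This shows that $\Phi^0_F$ is a torsor under $C^0/R(F)$ whenever it is nonempty.

For infinite $X$, the set $\Phi_F^0$ is the limit of the corresponding sets for finite subsets of $X$.
A cofiltered limit of nonempty finite dimensional affine spaces is nonempty, so again $\Phi^0_F\neq\emptyset$.
The action of $C^0$ just described is, up to a nonzero scalar, the monodromy of \eqref{eq:fibration}.
The claims about $\Phi_F$ follow.

(2) Choose a point in each component $c$, and let $\sA_c$ be the corresponding unitarizable fusion corner.
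Taking homs out of these points embeds our 2-category fully faithfully in $\bigoplus_c\Mod(\sA_c)$.
Indeed, on finitely many objects, this is the Morita equivalence between an indecomposable multifusion category and its corner.
Now apply Fact \ref{fact:modules}.
\end{proof}

We will need the following consequence, which also follows from \cite[\S5]{GHR} with \cite{Reu,CGGH}.

\begin{lem}\label{lem:extension}
A faithfully $G$-graded fusion category $\sA$ with unitarizable trivial component is unitarizable.
\end{lem}
\begin{proof}
The 2-category with object set $G$ and homs $\sA_{g^{-1}h}$ is unitarizable by (2).
By (1), its unitary structures with object set $G$ form a $K(V,1)$ for a real vector space $V$.
The group $G$ acts freely on the objects, with quotient the graded category $\sA$.
So a homotopy fixed point is a unitary structure on $\sA$, and one exists since $H^2(G;V)=0$.
\end{proof}

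\section{Averaging}\label{sec:averaging}

This section uses Theorem \ref{thm:main} only for $n=2$.

\subsection{Traces}

\begin{construction}\label{const:trace}
Let $u:s\to t$ be a 1-morphism in a locally unitary $N$-category $\cA$, where $N\geq2$.
Choose an adjoint $u^*$ with unit $v:1_s\to u\cdot u^*$.
For each linear functor $G:\cA\to\cD$, we define $\tau_u^G:S(Gu)\to S(Gs)$ recursively by
$$
\tau^G_u(y):=
\begin{cases}
Gv\circ(y\cdot Gu^*)\circ G(v^\dag)&\text{if }N=2,\\
\tau^G_v\big(Gv\circ(y\cdot Gu^*)\big)&\text{if }N\geq3.
\end{cases}
$$
In the first line, $\dag$ refers to a fixed unitary structure on $\cA$.
In the second, $v$ is a 1-morphism of $\cA(s,s)$.
All choices are made in $\cA$, once and for all.
The formulas make sense for any $N$-category $\cD$ whose top morphisms form vector spaces, semisimple or not.
\end{construction}

\begin{lem}\label{lem:trace}
The maps $\tau^G_u$ have the following properties.
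\begin{enumerate}[label=($\tau$\arabic*)]
\item\label{t1} They commute with linear functors $\cD\to\cD'$.
\item\label{t2} $\tau^G_u((z\cdot Gu)\,y)=z\,\tau^G_u(y)$ for $z\in S(Gs)$.
\item\label{t3} Suppose $\cD$ is locally unitary and $y$ is a nonzero idempotent. If $N=2$, suppose also that $y=e\cdot Gu\cdot e'$ for idempotents $e,e'$. Then $\tau_u^G(y)$ is a nonzero nonnegative element of $R(Gs)$.
\end{enumerate}
\end{lem}
\begin{proof}
Property \ref{t1} is clear, and \ref{t2} follows by induction from the interchange law.
For \ref{t3}, note that $y':=Gv\circ(y\cdot Gu^*)$ is nonzero: whiskering it by $Gu$ and composing with the counit recovers $y$.
If $N\geq3$, then $y'$ is an idempotent whiskered from the target of $Gv$, and we use induction.
If $N=2$, we may take $\cD$ and $G$ unitary by Theorem \ref{thm:main}.
Idempotents in commutative $\rm C^*$-algebras are self-adjoint, so $y$ is a projection.
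Then $\tau_u^G(y)=y'\circ y'^\dag$.
\end{proof}

\begin{lem}\label{lem:dominate}
If $\Gamma$ dominates a locally unitary $\cA$, then a natural family $z\in R(G)$ which vanishes on $\Gamma$ is zero.
In particular, $R(G)$ is finite dimensional when $\cA$ is finite.
\end{lem}
\begin{proof}
Given a point $(a,e)$, choose $u:a\to\gamma\in\Gamma$ with $e\cdot u\neq0$.
By \ref{t2} and \ref{t3}, $\tau_u^{\id}(e\cdot u)=ce$ with $c>0$.
Since $z_a\cdot Gu=Gu\cdot z_\gamma=0$, we get
$c\,z_aG(e)=\tau^G_u\big((z_aG(e))\cdot Gu\big)=0$.
Now sum over $e$.
\end{proof}

\subsection{Conditional expectations}

For the rest of this section, $n\geq3$ and $F:\cA\to\cB$ is a linear functor between locally unitary $n$-categories.
We abbreviate $Fg\cdot w$ to $g\cdot w$.

\begin{construction}
Given $g:a'\to a$ in $\cA$, choose an adjoint $g^*$ with unit $\eta:1_a\to g^*\cdot g$.
Each $w:Fa\to b$ in $\cB$ defines a functor $G_w:=(-)\cdot w:\cA(a,a)\to\cB(Fa,b)$.
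Set
$$\bbE_g:S(g\cdot w)\to S(w),\qquad \bbE_g(y):=\tau_\eta^{G_w}\big((\eta\cdot w)\circ(g^*\cdot y)\big).$$
\end{construction}

\begin{lem}
The maps $\bbE_g$ have the following properties.
\begin{enumerate}[label=($\bbE$\arabic*)]
\item\label{E1} $\bbE_g((g\cdot z)\,y)=z\,\bbE_g(y)$ for $z\in S(w)$.
\item\label{E2} $\bbE_g(y\cdot w')=\bbE_g(y)\cdot w'$ for $w':b\to b'$.
\item\label{E3} If $\theta:w\to\tilde w$ is a 2-morphism and $y,\tilde y$ agree along $g\cdot\theta$, then $\bbE_g(y),\bbE_g(\tilde y)$ agree along $\theta$.
\item\label{E4} $\bbE_g$ sends nonzero nonnegative elements to nonzero nonnegative elements.
\end{enumerate}
\end{lem}
\begin{proof}
Properties \ref{E1} and \ref{E2} follow from \ref{t2} and \ref{t1}, respectively.
For \ref{E3}, view $\theta$ as an object of the arrow category of $\cB(Fa,b)$.
Homs in the arrow category are pullbacks, so the algebra $S$ of this object consists of the pairs which agree along $\theta$.
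Apply Construction \ref{const:trace} to the functor $(-)\cdot\theta$ into the arrow category, and apply \ref{t1} to the source and target functors.

For \ref{E4}, let $y$ be a nonzero idempotent.
The idempotent
\begin{equation}\label{eq:nonzero}
(\eta\cdot w)\circ(g^*\cdot y)
\end{equation}
is nonzero, since whiskering it by $g$ and composing with the counit recovers $y$.
So \ref{t3} applies.
\end{proof}

\subsection{The Hochschild complex}

\begin{defn}\label{defn:complex}
Let $X$ be a set of objects of $\cA$.
Define $C^0$ as in \eqref{eq:fibration}, and for $k\geq1$, set
$$C^k:=\prod_{a_0,\dots,a_k\in X}R\Big(\cA(a_0,a_1)\otimes\cdots\otimes\cA(a_{k-1},a_k)\longrightarrow\cB(Fa_0,Fa_k)\Big),$$
where the functor composes and then applies $F$.
A cochain thus assigns $\phi(f_1,\dots,f_k)\in R(F(f_1\cdots f_k))$ to composable 1-morphisms, naturally in each variable.
The differential is
\begin{align*}
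\delta\phi(f_0,\dots,f_k):=f_0\cdot\phi(f_1,\dots,f_k)&+\sum_{i=1}^k(-1)^i\phi(f_0,\dots,f_{i-1}\cdot f_i,\dots,f_k)\\
&+(-1)^{k+1}\phi(f_0,\dots,f_{k-1})\cdot f_k.
\end{align*}
When $X$ presents $\cA$, we have $H^0(C)=R(F)$.
\end{defn}

\begin{thm}\label{thm:acyclic}
$H^k(C)=0$ for all $k\geq1$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:dominate}, each $C^k$ is finite dimensional when $X$ is finite.
Cofiltered limits are exact on finite dimensional vector spaces, so we may assume that $X$ is finite.

\emph{Step 1: a random walk.}
For $a\in X$ and $w:Fa\to b$, let $W(w)$ be the algebra of natural families
$$\psi(g)\in R(g\cdot w),\qquad g:a'\to a,\quad a'\in X.$$
It is finite dimensional by Lemma \ref{lem:dominate}.
It contains $R(w)$ as the \emph{constant} families $g\mapsto g\cdot z$.

For each $a'\in X$, choose a finite set $\Gamma(a')$ of 1-morphisms from objects of $X$ to $a'$ which contains $1_{a'}$ and dominates every $\cA(a'',a')$ with $a''\in X$.
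The element $\nu_{a'}:=\sum_{\gamma\in\Gamma(a')}\bbE_\gamma(1)\in R(Fa')$ is nonnegative.
It is invertible, by \ref{E1} and \ref{E4} for $\gamma=1_{a'}$.
Define
$$(T\psi)(g):=(\nu_{a'}^{-1}\cdot g\cdot w)\sum_{\gamma\in\Gamma(a')}\bbE_\gamma\big(\psi(\gamma\cdot g)\big).$$
This is a natural family by \ref{E3}.
The operator $T$ on $W(w)$ is $R(w)$-linear by \ref{E1}, unital by \ref{E2}, and positive by \ref{E4}.
So it is a stochastic matrix, and its Ces\`aro means converge to a projection $\av$ onto its fixed points.

\emph{Step 2: fixed points are constant.}
Suppose $T\psi=\psi$.
We may assume $\psi=e\psi$ for a minimal idempotent $e\in R(w)$.
Let $\lambda$ be the largest value of $\psi$ under $e$.
Then $\chi:=\lambda e-\psi$ is fixed and nonnegative, and $\chi(g)e_0=0$ for some $g:a'\to a$ and some minimal idempotent $e_0\leq g\cdot e$.
By \ref{E1} and \ref{E4},
$$\chi(\gamma\cdot g)\,(\gamma\cdot e_0)=0\qquad\text{for all }\gamma\in\Gamma(a').$$
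The left hand side is natural in $\gamma$.
By Lemma \ref{lem:dominate}, it also vanishes for $\gamma=g^*:a\to a'$.
Since $\chi(1_a)$ and $\chi(g^*\cdot g)$ agree along $\eta\cdot w$, the element $\chi(1_a)$ annihilates the idempotent \eqref{eq:nonzero} for $y=e_0$.
This idempotent is nonzero and lies under $e$, while $\chi(1_a)$ is a multiple of $e$.
Hence $\chi(1_a)=0$, i.e., $\psi(1_a)=\lambda e$.
The same argument applies to the smallest value of $\psi$, so $\psi$ is constant.

\emph{Step 3: a contracting homotopy.}
We now have projections $\av:W(w)\to R(w)$.
For $f:a_0\to a$, the substitution $\psi\mapsto\psi(-\cdot f)$ commutes with $T$ by construction.
So does $\psi\mapsto\psi\cdot w'$, by \ref{E2}.
Therefore
\begin{equation}\label{eq:av}
\av\big(\psi(-\cdot f)\big)=f\cdot\av(\psi)\qquad\text{and}\qquad\av(\psi\cdot w')=\av(\psi)\cdot w'.
\end{equation}
By \ref{E3}, if $\psi,\tilde\psi$ agree along $g\cdot\theta$ for all $g$, then $\av(\psi),\av(\tilde\psi)$ agree along $\theta$.
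Thus
$$(h\phi)(f_1,\dots,f_{k-1}):=\av\big(\phi(-,f_1,\dots,f_{k-1})\big)$$
defines a map $h:C^k\to C^{k-1}$ for $k\geq1$.
Apply $\av$ in the variable $f_0$ to the formula for $\delta\phi$.
The first term gives $\phi$, and by \eqref{eq:av}, the others give $-\delta h\phi$.
So $h\delta+\delta h=\id$ in positive degrees.
\end{proof}

\section{The inductive step}\label{sec:induction}

\begin{proof}[Proof of Theorem \ref{thm:main} for $n\geq3$]
Let $\sV$ and $\sW$ consist of the finite unitary and finite linear $(n-1)$-categories, and set $m:=n-2$.
By induction, the fiber of $U:\sV\to\sW$ over each functor $G$ is a $K(R(G),m)$.
So we may use the obstruction theory in Appendix \ref{app:obstruction} below.
The identification of $\pi_m$ with $R(G)$ is given by evaluation at objects.
By Lemma \ref{lem:objects}, the complex appearing there is that of Definition \ref{defn:complex}, in positive degrees.

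(1) By Theorem \ref{thm:acyclic} and Proposition \ref{prop:obstruction}(2), $\Phi_F^0$ is a $K(P,m)$, where $P:=\ker(\delta:C^1\to C^2)$.
The long exact sequence of \eqref{eq:fibration} shows that $\Phi_F$ is connected, and that its only possible homotopy groups appear in
$$0\longrightarrow\pi_{n-1}\Phi_F\longrightarrow C^0\overset{\partial}{\longrightarrow}P\longrightarrow\pi_{n-2}\Phi_F\longrightarrow0.$$
We compute $\partial$ by evaluating at a 1-morphism $f:a\to a'$.
Elements $z\in S(Fa)^\times$ and $z'\in S(Fa')^\times$ transport $Ff$ by $z^{-1}\cdot Ff\cdot z'\in S(Ff)^\times$.
Taking $\log|\cdot|$ as in Lemma \ref{lem:objects} gives $\partial=\pm\delta$.
By Theorem \ref{thm:acyclic}, $\partial$ is surjective with kernel $R(F)$.

(2) The hom categories of a locally unitary $n$-category are locally unitary, so they lift to $\sV$ by induction.
Apply Theorem \ref{thm:acyclic} with $F=\id$, and then Proposition \ref{prop:obstruction}(1).
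\end{proof}

\section{Characterization of unitarizable higher categories}\label{sec:characterization}

\subsection{Surfaces between unitary anyon theories}

It remains to deduce local unitarity from the condition on the categories $\fB(x)$.
We write $\sA'$ for the centralizer of $\sA$, and refer to \cite[\S3--4]{DGNO} for centralizers and de-equivariantization.

\begin{lem}\label{lem:centralizer}
Let $\sA$ be a fusion subcategory of a nondegenerate braided fusion category $\sZ$.
If $\sA$ and $\sA'$ are unitarizable, then so is $\sZ$.
\end{lem}
\begin{proof}
The category $\sS:=\sA\cap\sA'$ is symmetric, and $\sS'=\sA\vee\sA'$ by the double centralizer theorem.
So $\sS'$ is a dominant image of $\sA\boxtimes\sA'$, and is unitarizable.
Let $\sT=\mathsf{Rep}(G)$ be the maximal Tannakian subcategory of $\sS$ \cite{Del}.
The de-equivariantization $\sS_G$ is $\mathsf{Vect}$ or $\mathsf{sVect}$.
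Its centralizer in $(\sT')_G$ is $(\sS')_G$, a dominant image of $\sS'$.

Monodromy with the generator of $\sS_G$ exhibits $(\sT')_G$ as an extension of $(\sS')_G$ by a group of order at most 2.
Next, $\sZ_G$ is a $G$-extension of $(\sT')_G$.
Finally, $\sZ=(\sZ_G)^G$ is Morita equivalent to the $G$-extension $\sZ_G\rtimes G$ \cite{Nik}.
Three applications of Lemma \ref{lem:extension} finish the proof.
\end{proof}

Step 1 of the next proof is a variant of the argument of \cite{JFY} for fusion 2-categories without line operators.

\begin{prop}\label{prop:surface}
Let $f:x\to y$ be a 1-morphism in a locally finite 3-category.
If $\fB(x)$ and $\fB(y)$ are unitarizable, then so is $\sE:=\End(f)$.
\end{prop}
\begin{proof}
Choose an adjoint $f^*$ with unit $\eta:1_x\to f\cdot f^*$.
For $s\in\End(f^*)$ and $t\in\sE$, set $s\boxtimes t:=(f^*\cdot t)\circ(s\cdot f)\in\End(f^*\cdot f)$.
Let $\sD$ be the full multifusion subcategory generated by these objects.
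Each $b\in\fB(x)$ has a \emph{balancing} isomorphism $1\boxtimes(b\cdot f)\cong(f^*\cdot b)\boxtimes1$, as both sides are $f^*\cdot b\cdot f$.

\emph{Step 1: every morphism $1\to s\boxtimes t$ factors as}
\begin{equation}\label{eq:factor}
1\longrightarrow1\boxtimes(t\circ(b\cdot f))\cong(f^*\cdot b)\boxtimes t\longrightarrow s\boxtimes t,
\end{equation}
\emph{where $b\in\fB(x)$, the middle map is the balancing, and the outer maps come from $\sE$ and $\End(f^*)$.}

Taking mates gives equivalences
$$\End(f^*)\simeq\Hom(1_x,f\cdot f^*)\qquad\text{and}\qquad\End(f^*\cdot f)\simeq\Hom(f,f\cdot f^*\cdot f).$$
The first sends $s$ to $k:=\eta\circ(f\cdot s)$, and sends $f^*\cdot b$ to $b\circ\eta$.
The second sends $1$ to $\eta\cdot f$, and sends $s\boxtimes t$ to $t\circ(k\cdot f)$.
Choose the adjoint $\eta^*$ for which $-\circ\eta$ is left adjoint to $-\circ\eta^*$.
Set $b:=k\circ\eta^*$, with counit $b\circ\eta\to k$.
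Whiskering this adjunction by $f$ gives a bijection
$$\Hom\big(1,t\circ(b\cdot f)\big)\longrightarrow\Hom\big(\eta\cdot f,t\circ(k\cdot f)\big),$$
which composes with the counit.
Taking mates again gives \eqref{eq:factor}.

\emph{Step 2: the centralizer of $\fB(x)$ in $Z(\sE)$ is unitarizable.}
The category $\sM:=\Hom(f^*\cdot f,1_y)$ is a $\sD$-module.
Taking mates identifies it with $\sE$, in such a way that $\sE$ and $\End(f^*)\simeq\sE^{\rm mp}$ act by multiplication on the two sides.
Under this identification, the balancing for $b$ acts by the half-braiding of $b\cdot f\in Z(\sE)$.

An object $c\in Z(\sE)$ defines a bimodule endofunctor $c\otimes-$ of $\sE$.
Its modulator is natural with respect to the balancing for $b$ exactly when $c$ centralizes $b\cdot f$.
Suppose this holds for all $b$.
By Step 1, the modulator is then natural for every morphism $1\to s\boxtimes t$.
By rigidity, it is natural for every morphism between objects of the form $s\boxtimes t$, and so it extends uniquely to their summands.
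We thus obtain a fully faithful tensor functor from the centralizer of $\fB(x)$ to $\Fun_\sD(\sM,\sM)$.

Consider the multifusion category spanned by the two objects $1_y$ and $f^*\cdot f$.
Its indecomposable summands which meet $1_y$ share a corner with $\fB(y)$, so they are unitarizable.
The other summands act by zero on $\sM$.
Hence $\sD$ acts through a unitarizable direct summand, and $\Fun_\sD(\sM,\sM)$ is unitarizable.

\emph{Step 3.}
Let $\sE_0$ be an indecomposable summand of $\sE$.
The image of $\fB(x)$ in $Z(\sE_0)$ is unitarizable, and so is its centralizer by Step 2.
By Lemma \ref{lem:centralizer}, $Z(\sE_0)$ is unitarizable.
Any fusion corner of $\sE_0$ is a dominant image of $Z(\sE_0)$, so $\sE_0$ is unitarizable.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Part (3) is Theorem \ref{thm:main}(1).
The condition in (1) is clearly necessary.
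If it holds, then Proposition \ref{prop:surface}, applied to each hom 3-category, shows that $\cC$ is locally unitary.
So $\cC$ is unitarizable by Theorem \ref{thm:main}(2).

For (2), observe that any unitarization of an equivalence is an equivalence.
Indeed, the inverse is unitarizable, and both composites are equivalent to identities since $\Phi_{\id}$ is connected.
Hence the space of unitary structures is connected, with loop space $\Phi_{\id}=K(\bbR^{\pi_0\cC},n-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $k=1$, and view a fusion $n$-category as an $(n+1)$-category presented by one object.
The space of unitarizations of a monoidal functor $F$ is then $\Phi_F^0$.
As the unit of the target is simple, $C^0=\bbR=R(F)$.
So $\Phi^0_F$ is contractible by Theorem \ref{thm:main}(1), which proves full faithfulness.
The image is described by Theorem \ref{thm:A}(1), applied to the delooping.

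This fully faithful functor is symmetric monoidal.
It therefore induces a fully faithful functor on algebras over any operad, whose image consists of the algebras with underlying object in the image.
The case $k>1$ now follows from Dunn additivity \cite[Thm.~5.1.2.2]{Lur}.
\end{proof}

\begin{proof}[Proof of the Corollary]
If $\cC$ is a braided fusion 2-category, then $\Omega\cC$ is a symmetric fusion category.
It is monoidally equivalent to $\mathsf{Rep}(G)$ for a finite group $G$ \cite{Del}, so Theorem \ref{thm:B} applies.
The Drinfeld center of a fusion 2-category is a braided fusion 2-category by \cite{Dec}.
\end{proof}

\begin{defn}\label{defn:dense}
A functor of linear 1-categories is \emph{dense} if it is an equivalence.
For $n\geq2$, a functor of linear $n$-categories is \emph{dense} if its image dominates and it is dense on all hom categories.
\end{defn}

If $b$ is a condensate of $a$ \cite{GJF}, the 1-morphism $b\to a$ is nonzero on every point of $b$.
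So adjoining condensates, at any level, gives a dense functor.
An \emph{extension} of the unitary structure along $J:\cA\to\cC$ is a unitary structure on $\cC$ together with a unitarization of $J$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Theorem \ref{thm:A}, we may assume $\cC$ is unitarizable.
The space of extensions fibers over $K(R(\id_\cC),n)$ with fiber $\Phi_J=K(R(J),n-1)$.
The boundary map is, up to sign, the restriction $R(\id_\cC)\to R(J)$.
It is injective by Lemma \ref{lem:dominate}, and we must show it is surjective.

First, being joined is already an equivalence relation on the points of $\cC$.
It is symmetric by taking adjoints.
If $e\cdot u\cdot e'$ and $e'\cdot u'\cdot e''$ are nonzero, then by \ref{E1}, \ref{E2}, and \ref{E4} with $F=\id$,
$$\bbE_u(e\cdot u\cdot e'\cdot u'\cdot e'')=c\,(e'\cdot u'\cdot e'')\qquad\text{with }c>0,$$
which gives transitivity.

Now let $z\in R(J)$.
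The natural family $u\mapsto z_a\cdot u-u\cdot z_{a'}$ on $\cC(Ja,Ja')$ vanishes on the image of $\cA(a,a')$, so it vanishes by Lemma \ref{lem:dominate}.
Thus $z$ takes equal values at any two points in the image of $J$ which lie in the same component of $\cC$.
So $z$ extends to a function on $\pi_0\cC$.
\end{proof}

\begin{ex}
Let $\sU$ be a unitary braided fusion category, and consider a tensored rigid $\sU$-monoidal category whose underlying category $\sA$ is fusion.
It corresponds to a braided functor $\sU\to Z(\sA)$ \cite{MP}, and its enriched center is the centralizer of the image.
If the enriched center is unitarizable, then so are $Z(\sA)$ and $\sA$, by Lemma \ref{lem:centralizer}.
The braided functor is then unitarizable by Theorem \ref{thm:B}, and all half-braidings are unitary \cite{Gal}.
By \cite[Thm.~B]{DHP}, our category is equivalent to a dagger $\sU$-monoidal category.
\end{ex}

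\appendix
\section{Obstruction theory}\label{app:obstruction}

We record the form of $A_\infty$ obstruction theory (cf.~\cite{Rob}) used in \S\ref{sec:induction}.
Let $p:\sV\to\sW$ be a symmetric monoidal functor and let $m\geq1$.
Suppose that the fiber of $\Map(A,B)\to\Map(pA,pB)$ over each $G$ is a $K(M(G),m)$ with $M(G)$ abelian.

Let $F:\cA\to\cB$ be a $\sW$-functor, let $X$ present $\cA$, and fix lifts to $\sV$ of the hom objects.
For $k\geq1$, define $C^k$ as in Definition \ref{defn:complex}, with $M$ in place of $R$.
Composition and tensor product of lifts induce maps on $\pi_m$, which define the $k+2$ terms of $\delta:C^k\to C^{k+1}$.

\begin{prop}\label{prop:obstruction}
\
\begin{enumerate}[label=(\arabic*)]
\item If $F=\id$ and $H^{m+3}(C)=0$, then $\cA$ lifts to a $\sV$-category with object set $X$.
\item Suppose $\cA$, $\cB$, and the map on objects have been lifted to $\sV$. If $H^k(C)=0$ for $2\leq k\leq m+2$, then the space of lifts of $F$ is a $K(\ker(\delta|_{C^1}),m)$.
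\end{enumerate}
\end{prop}
\begin{proof}
\emph{Units.}
Enriched categories with object set $X$ are associative algebras in $X\times X$ matrices of presheaves.
By \cite[Thm.~5.4.3.8]{Lur}, unital algebras and maps are the same as non-unital algebras and maps which have, respectively preserve, a unit up to homotopy.
A non-unital lift of a unital structure has this property.
Indeed, the unit maps lift, and two lifts of homotopic maps are homotopic since the fibers are connected.
So we may discard units.

\emph{Cells.}
We model $\infty$-operads by topological colored operads \cite{CM,CHH}, and use the standard cellular resolutions $\cQ$ \cite{Sta,BV}.
In case (1), $\cQ$ is freely generated by an associahedron $K_k$, of dimension $k-2$, for each $k\geq2$ and each tuple $(a_0,\dots,a_k)$.
Here we let $\cQ_0$ be the trivial suboperad.
In case (2), $\cQ_0$ consists of two such operads, for the source and the target.
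Then $\cQ$ is obtained by attaching a multiplihedron $J_k$, of dimension $k-1$, for each $k\geq1$ and each tuple.

The given structure is a map from $\cQ$ to the operad of $\sW$.
Pulling back the operad of $\sV$ gives a fibration of operads over $\cQ$, whose fibers are the spaces $K(M(G),m)$, with a section over $\cQ_0$.
We want the space of its extensions to $\cQ$.

\emph{Obstructions.}
Let $\cQ^j$ be generated by $\cQ_0$ and the new cells of dimension at most $j$.
The fibers are $(m-1)$-connected, so the section extends to $\cQ^m$.
It is then defined on the $m$-skeleton of each polytope, where it has an ordinary cellular obstruction cocycle.
Every face of a polytope is a product of generating cells.
If an $(m+1)$-dimensional face has no new factor of dimension $m+1$, then the section is already defined on it.
Otherwise, its other factors are points, and its obstruction is the image under composition of the obstruction on that factor.

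The facets of $K_{k+1}$ with a factor $K_k$ are the $k+2$ composites of $K_k$ with $K_2$.
The facets of $J_{k+1}$ with a factor $J_k$ are the $k$ composites $J_k\circ_iK_2$, together with $K_2(J_1,J_k)$ and $K_2(J_k,J_1)$.
With their incidence signs, these give the terms of $\delta$.
So the obstructions on the new $(m+1)$-cells form a $\delta$-cocycle, which lies in $C^{m+3}$ in case (1) and in $C^{m+2}$ in case (2).
For the same reason, altering the section on the new $m$-cells by a cochain changes this cocycle by the coboundary of that cochain.
By hypothesis, we can make the cocycle vanish.
The section then extends to $\cQ^{m+1}$, and on to $\cQ$, as the fibers have no higher homotopy.

\emph{Homotopy groups in case (2).}
The space of lifts is the limit of the tower of spaces $L_j$ of sections over $\cQ^j$.
The nonempty fibers of $L_j\to L_{j-1}$ are products of $j$-fold loop spaces of the $K(M(G),m)$.
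So they are $K(C^{j+1},m-j)$'s for $j\leq m$, and they are contractible for $j>m$.
The computation above, applied to families of sections parametrized by spheres, identifies the connecting maps of this tower with $\delta$.
Hence $\pi_m=\ker(\delta|_{C^1})$, and $\pi_i=H^{m-i+1}(C)=0$ for $0\leq i<m$.
\end{proof}

\end{document}
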